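\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\sN{{\mathfrak S}_N}
\def\sln{\mathfrak{sl}_n}
\def\Vir{\operatorname{Vir}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\A{{\cal A}}
\def\B{{\cal B}}
\def\D{{\cal D}}
\def\K{{\cal K}}
\def\W{{\cal W}}
\def\X{{\cal X}}
\def\eps{\varepsilon}
\def\la{\lambda}
\def\La{\Lambda}
\def\Om{\Omega}
\def\om{\omega}
\def\si{\sigma}
\def\beq{\begin{equation}}
\def\eeq{\end{equation}}

\title{The Virasoro algebra as a limit of the group algebras of the symmetric groups: the Koo--Saleur formula for the $SU(n)$ Heisenberg chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that in the Schur--Weyl module $(\C^n)^{\otimes N}$, near the ground state of the Heisenberg Hamiltonian, the Fourier modes of the Coxeter generators of $\sN$ converge to Virasoro operators with central charge $n-1$. The limit space is the tensor square of the basic representation of $\widehat\sln$, and the Fourier modes of the action of $\sln$ converge to its currents. This proves the Koo--Saleur conjecture for the antiferromagnetic Heisenberg chain and for all its $SU(n)$ analogs, including the conformal correction to the ground state energy.
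\end{abstract}

\section{Introduction}

Tsilevich and Vershik \cite{SW,TV} noticed that, as $N\to\infty$, the Schur--Weyl decomposition of $(\C^2)^{\otimes N}$ takes the same shape as the decomposition
$$
L_{0,1}=\bigoplus_{k\ge0}M_{2k+1}\otimes L(1,k^2)
$$
of the basic $\widehat{\mathfrak{sl}}_2$-module, with the symmetric group in place of the Virasoro algebra $\Vir$. They constructed a graded isomorphism under which $L_0$ becomes the stable major index of a Young tableau. That isomorphism is not unique, and it does not express the Virasoro operators through permutations. Here we obtain such an expression, for $(\C^n)^{\otimes N}$ with any $n$.

The candidate formula comes from physics. The sum $H$ of the cyclic Coxeter generators is, up to normalization, the Coxeter--Laplace operator of \cite{SW}. It is the Hamiltonian of the Heisenberg antiferromagnet for $n=2$ and of the Uimin--Lai--Sutherland chain \cite{Su} in general. Affleck \cite{Aff} predicted that its scaling limit is the level~1 Wess--Zumino--Witten model. Koo and Saleur \cite{KS} conjectured that the Fourier modes of the summands of $H$ converge to Virasoro operators. They considered Temperley--Lieb chains, which include the case $n=2$; see \cite{MiV} for the general formulation and \cite{GJS} for a detailed numerical study.

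The proofs of the Koo--Saleur formula available in the literature concern chains that reduce to free fermions \cite{GRS,ZW,OS}. For the interacting six-vertex model, which corresponds to $n=2$, the condensation of Bethe roots is proved in \cite{Koz,DKKMT}. Its height function in the plane was recently shown to converge to the Gaussian free field \cite{DKLM,OA}. These results do not treat the energy density or the case $n\ge3$.

Our key observation is that the double commutator of a Fourier mode with two transfer matrices has small {\it operator norm} when the two spectral parameters are far apart. In the limit this becomes the wave equation, which splits every mode into two chiral parts. Two sum rules then show that the level is less than $2$ and the central charge is less than $n-\frac12$. Together with unitarity and the nonvanishing of the level, this determines both. No formulas for eigenvectors or form factors are used.

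The main Theorem~\ref{main} is stated in Sec.~\ref{sec:main}. Sections~\ref{sec:tm} and~\ref{sec:low} deal with transfer matrices and their low-lying eigenvalues. In Sec.~\ref{sec:gs} we find the ground state energy, and in Sec.~\ref{sec:est} we estimate the modes. In Sec.~\ref{sec:lim} we identify their limits on all vectors of bounded energy (Theorem~\ref{th:lim}) and deduce Theorem~\ref{main}. We do not prove that the limit space of Theorem~\ref{main}, or any prescribed extension of it, exhausts the low-lying spectrum; see the final remark.

\medskip
{\it Throughout, $n\ge2$ is fixed and $N\to\infty$ through multiples of $n$. The letter $C$ denotes positive constants independent of $N$.}

\section{Coxeter generators and the basic representation}\label{sec:main}

Let $\X_N=(\C^n)^{\otimes N}$, with factors indexed by $x\in\Z/N$. Let $\si_x$ be the transposition $(x,x+1)$, and put $H=\sum_x\si_x$. Write $X_x$ for $X\in\sln$ acting in the factor $x$. Set
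$$
\theta=\frac{2\pi}N,\qquad v=\frac{2\pi}n,\qquad e=-1+2\sum_{j\ge1}\frac1{nj(nj+1)}.
$$
For $m\in\Z$, define $S_m(X)=\sum_xe^{im\theta x}X_x$ and the elements
$$
H_m=\frac1{\theta v}\sum_xe^{im\theta(x+1/2)}(\si_x-e),\qquad
P_m=\frac{-i}{\theta v^2}\sum_xe^{im\theta x}[\si_{x-1},\si_x]
$$
of $\C[\sN]$. With $\{m\}=\frac2\theta\sin\frac{m\theta}2$, a direct computation gives
\beq\label{comm}
\begin{gathered}
{}[H_m,H_l]=\{m-l\}P_{m+l},\qquad [H_m,S_l(X)]=\{l\}I_{m+l}(X),\\
[S_m(X),S_l(X')]=S_{m+l}([X,X']),
\end{gathered}
\eeq
where $I_m(X)=\frac iv\sum_xe^{im\theta(x+1/2)}[X_x,\si_x]$. By {\it energy} we mean the eigenvalue of $H_0$. The projection onto energies $\le E$ is denoted by $\Pi_E$.

Every irreducible $\sln$-submodule of $\X_N$ has a zero weight, so $H$ attains its minimum on the zero weight space. This space is spanned by the words containing each letter $N/n$ times. Multiply each word by $(-1)^{\rm inv}$, where inv is the number of inversions. The matrix of $H$ becomes irreducible with nonpositive off-diagonal entries, as in \cite{AL}. Its unit Perron--Frobenius vector $\Om_N$ is the {\it ground state}.

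Let $\W$ be the algebraic tensor square of the basic $\widehat\sln$-module, with its invariant inner product and vacuum vector $\Om$. Denote by $J_m(X)$ and $\bar J_m(X)$ the currents in the two factors. Let $L_m$ and $\bar L_m$ be the corresponding Sugawara operators \cite{Kac}, which represent $\Vir$ with central charge $n-1$.

\begin{theorem}\label{main}
There are linear maps $i_N:\W\to\X_N$ with $i_N\Om=\Om_N$ such that, for all $w,w'\in\W$, $m\in\Z$, and $X\in\sln$,
\begin{enumerate}
\item[{\rm1)}] $\langle i_Nw,i_Nw'\rangle\to\langle w,w'\rangle$;
\item[{\rm2)}] $\|S_m(X)i_Nw-i_N(J_m(X)+\bar J_{-m}(X))w\|\to0$;
\item[{\rm3)}] $\|H_mi_Nw-i_N(L_m+\bar L_{-m}-\frac{n-1}{12}\delta_{m,0})w\|\to0$;
\item[{\rm4)}] $\langle P_mi_Nw,i_Nw'\rangle\to\langle(L_m-\bar L_{-m})w,w'\rangle$.
\end{enumerate}
\end{theorem}

In particular, in the sense of matrix elements,
$$
L_m=\lim_{N\to\infty}\frac{H_m+P_m}2+\frac{n-1}{24}\delta_{m,0}.
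$$
This is the Koo--Saleur formula.

\section{Transfer matrices}\label{sec:tm}

For $0\le a\le n$ and $s\ge0$, let $\pi_{a,s}$ be the irreducible representation of $\mathfrak{gl}_n$ with Young diagram $(s^a)$, and let $d_{a,s}$ be its dimension. On $\pi_{a,s}\otimes\C^n$ consider
$$
R_{a,s}(u)=u+\frac{s-a}2-\sum_{i,j}\pi_{a,s}(E_{ij})\otimes E_{ji}.
$$
It is normal, with eigenvalues among $u\pm\frac{a+s}2$. Let $R^{(x)}_{a,s}$ be its copy acting on the auxiliary space $\pi_{a,s}$ and the factor $x$. Put $M_{a,s}=R_{a,s}^{(N)}\cdots R_{a,s}^{(1)}$, and let $T_{a,s}$ be its trace over the auxiliary space. We omit the indices if $a=s=1$.

We use three standard facts (see \cite{KNS}). First,
\beq\label{RTT}
R_{a,s}(w-u)M_{a,s}(w)M(u)=M(u)M_{a,s}(w)R_{a,s}(w-u),
\eeq
where $R_{a,s}$ acts on the two auxiliary spaces. Second, all $T_{a,s}(u)$ commute. Third, for $0<a<n$ and $s\ge1$ they satisfy the $T$-system
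\beq\label{Tsys}
T_{a,s}(u+\tfrac12)T_{a,s}(u-\tfrac12)=T_{a+1,s}(u)T_{a-1,s}(u)+T_{a,s+1}(u)T_{a,s-1}(u).
\eeq
Let $U$ be the cyclic shift, $UX_xU^{-1}=X_{x+1}$. Expanding the product gives
\beq\label{taylor}
(-1)^NT(u)=U\Bigl(1-uH+\frac{u^2}2\bigl(H^2-N-\sum_x[\si_{x-1},\si_x]\bigr)+O(u^3)\Bigr).
\eeq

Let $\Sigma$ be the strip $0\le\Re u\le n/2$, and let $G$ be its Green function. With $b=\frac{a+s}2$ and $b'=\frac{n-a+s}2$, set
$$
B_{a,s}(u)=n\,\frac{\Gamma(1+\frac{b-u}n)\,\Gamma(\frac12+\frac{b'+u}n)}{\Gamma(\frac{b+u}n)\,\Gamma(\frac12+\frac{b'-u}n)},\qquad
\tau_{a,s}=\frac{T_{a,s}}{B_{a,s}^N},\qquad \tau_a=\tau_{a,1}.
$$
We only need pairs $(a,s)$ with $b,b'>0$. Then $B_{a,s}$ is analytic and has no zeros in $\Sigma$, and $|B_{a,s}(u)|\sim|u|$ at infinity. Moreover, $|B_{a,s}(iy)|=|b+iy|$ and $B_{n-a,s}(\frac n2-u)=B_{a,s}(u)$. For $B=B_{1,1}$ we have $B(u)B(-u)=1-u^2$ and $\log B(u)=-eu-u^2/2+O(u^3)$.

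\begin{lemma}\label{l:bound}
For $u\in\Sigma$, the matrix entries of $M_{a,s}(u)/B_{a,s}(u)^N$ have norm at most $1$; hence $\|\tau_{a,s}(u)\|\le d_{a,s}$. The $\tau_{a,s}$ satisfy~\eqref{Tsys}, with $\tau_{0,s}=1$, $\tau_{n,s}=(-1)^N$, and $|\tau_{a,0}(u)|=e^{-NG(u,a/2)}$. Furthermore,
\beq\label{adj}
\tau_{n-a,s}(\tfrac n2-\bar u)=(-1)^N\tau_{a,s}(u)^*,
\eeq
\beq\label{inv}
\|\tau(u)\tau(-\bar u)^*-1\|\le(C|u|)^N\quad\text{for small }|u|.
\eeq
\end{lemma}

\begin{proof}
Since $\pi_{n-a,s}=\pi_{a,s}^*\otimes\det^s$, we have $R_{n-a,s}(\frac n2-u)=-R_{a,s}(u)^t$, where $t$ is the transposition in the auxiliary space. This gives~\eqref{adj}. The matrix $M_{a,s}/B_{a,s}^N$ is unitary for $\Re u=0$, and its auxiliary transpose is unitary for $\Re u=n/2$. The maximum principle gives the bound.

The three products of the $B$'s corresponding to the three terms of~\eqref{Tsys} agree factor by factor, so the $\tau$'s satisfy~\eqref{Tsys}. The values for $a=0,n$ are immediate. The function $(u-\frac a2)/B_{a,0}(u)$ is bounded, has modulus $1$ on $\partial\Sigma$, and has a single zero; this gives $|\tau_{a,0}|$.

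Finally, $T(u)T(-\bar u)^*$ is a trace over $\C^n\otimes\C^n$ of a product of the matrices $R_1(u)R_2(-u)^t$. Each of them acts on the auxiliary vector $\sum e_i\otimes e_i$ by $1-u^2$, and is divisible by $u$ on the quotient by this vector. This proves~\eqref{inv}.
\end{proof}

By~\eqref{adj}, the transfer matrices have an orthonormal basis of joint eigenvectors. By~\eqref{taylor}, these are also eigenvectors of $U$ and of
$$
h=\tfrac12(H_0+P_0),\qquad \bar h=\tfrac12(H_0-P_0).
$$

\begin{lemma}\label{l:comm}
For $u,w\in\Sigma$, the commutator of $\tau_a(w)$ with an entry of $M(u)/B(u)^N$ has norm at most $C/(1+|u-w|)$. If $\Re u=\Re w=n/4$ and $A$ is $S_m(X)$ or $H_m$, then
$$
\bigl\|[[A,\tau(u)],\tau(w)]\bigr\|\le\frac{Cm^2}{1+|u-w|}.
$$
\end{lemma}

\begin{proof}
We have $R_{a,1}(z)/z=1+O(1/|z|)$. Thus the first claim follows from Lemma~\ref{l:bound} by taking the trace of~\eqref{RTT} over $\pi_{a,1}$. It also holds for the cyclic reorderings of $M$.

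Since $[X_x,R^{(x)}]=[R^{(x)},X]$, with $X$ acting in the auxiliary space, summation by parts writes $[S_m(X),T(u)]$ as a sum of $N$ terms $\tr(XM(u))$. In each term $M$ is cyclically reordered and the coefficient is $O(|m|/N)$. This settles the case of $S_m(X)$.

Let $T^{(x)}$ be the transfer matrix with the factor $x$ omitted. The identity $[\si_x,R^{(x+1)}R^{(x)}]=R^{(x)}-R^{(x+1)}$ gives $[\si_x,T]=T^{(x+1)}-T^{(x)}$. Take two auxiliary spaces. Write $R_1=R^{(x)}(u)$, $R_2=R^{(x)}(w)$, and $\rho=R(u-w)$. Let $Q$ be the cyclically ordered product of the matrices $R_1R_2$ over the remaining sites. By~\eqref{RTT},
$$
[T^{(x)}(u),T(w)]=\tr\bigl((R_2-\rho^{-1}R_2\rho)Q\bigr).
$$
Differentiating $\rho R_1R_2=R_2R_1\rho$ in $u$, we get $R_2-\rho^{-1}R_2\rho=[R_1R_2,\rho^{-1}]$. So the commutator is a difference of two consecutive cyclic reorderings of $\tr(\rho^{-1}M_1(u)M_2(w))$. (These traces are the current operators of Pozsgay \cite{Poz}.) After normalization they have norm at most $C\|\rho^{-1}\|\le C/(1+|u-w|)$. Two summations by parts produce the factor $\theta^{-1}(m\theta)^2N=2\pi m^2$.
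\end{proof}

\section{Low-lying eigenvalues}\label{sec:low}

In this section we fix a joint eigenvector and denote eigenvalues by the same letters as operators. Write $u=x+iy$, and put
$$
\Sigma'=\{\tfrac14\le x\le\tfrac n2-\tfrac14\},\qquad y_N=\frac{\log N}v,\qquad \eps(y)=C\exp(-Ne^{-v|y|}/C).
$$
The Green function is
$$
G(u,u')=\frac12\log\frac{\cosh v(y-y')-\cos v(x+x')}{\cosh v(y-y')-\cos v(x-x')}.
$$
By Lemma~\ref{l:bound},
\beq\label{approx}
\tau_a(u+\tfrac12)\tau_a(u-\tfrac12)=\tau_{a+1}(u)\tau_{a-1}(u)+O(\eps(y)),\qquad u\in\Sigma'.
\eeq

For $x=0$ put $g_a=\tau_a(u+\frac{a+1}2)$ and $f_a=\tau_{a+1}(u+\frac a2)$. For $x=n/2$ use the opposite shifts. Then~\eqref{approx} reads $f_{a-1}g_a-f_ag_{a-1}=O(\eps)$. We have $f_0/g_0=\tau(u)$ and, by~\eqref{adj}, $f_{n-1}/g_{n-1}=1/\overline{\tau(u)}$. Telescoping yields
\beq\label{bd}
\bigl||\tau(u)|^2-1\bigr|\le\frac{\eps(y)}{|g_1\cdots g_{n-2}|},\qquad u\in\partial\Sigma.
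\eeq
The arguments of $g_1,\ldots,g_{n-2}$ lie in $\Sigma'$.

Let $p(u,u')=G(u,u')/\sin vx'$, extended by continuity to $u'\in\partial\Sigma$. The Poisson--Jensen formula says that
\beq\label{PJ}
-\log|\tau(u)|=\int p(u,u')\,d\mu(u').
\eeq
Here $\mu$ has mass $\sin vx'$ at each zero $u'$ of $\tau$, and density $-\frac v{2\pi}\log|\tau|$ on $\partial\Sigma$. Its negative part $\mu_-$ lives on $\partial\Sigma$ and has bounded density. We have $p\ge C^{-1}e^{-v|y-y'|}\sin vx$, and
\beq\label{pas}
p(u,u')=2e^{-v|y-y'|}\sin vx+O(e^{-2v|y-y'|}),\qquad|y-y'|\ge1.
\eeq

Call the eigenvector {\it $r$-regular} if $|\tau_a(u)|\ge\frac12$ for all $a$ and all $u\in\Sigma'$ with $|y|\le y_N-r$. We always take $r$ large.

\begin{lemma}\label{l:reg}
Fix $r$. For $r$-regular eigenvectors, $h$ and $\bar h$ are uniformly bounded, and
\beq\label{exp}
\log\tau(u)=\log\om+i\theta\bigl(he^{ivu}-\bar he^{-ivu}\bigr)+O(N^{-2}e^{2v|y|})
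\eeq
for $u=0$ and for $u\in\Sigma'$, $|y|\le y_N-r-1$. Here $\om^{2n}=1$, and $\om$ depends on the eigenvector.
\end{lemma}

\begin{proof}
At heights $|y|\le y_N-r$ the density of $\mu$ is $O(\eps(y))$, by~\eqref{bd}. There are no zeros of $\tau$ at these heights. In $\Sigma'$ this is part of regularity. Elsewhere it follows from $\tau(u)\tau(u\pm1)=\tau_2(u\pm\frac12)+O(\eps)$, with the sign chosen so that $u\pm\frac12\in\Sigma'$.

Evaluating~\eqref{PJ} at $\frac n4\pm i(y_N-r)$ gives $\int_{|y'|\ge y_N-r}e^{-v|y'|}d|\mu|\le C/N$. Hence, by~\eqref{pas}, for $u\in\Sigma$ and $|y|\le y_N-r-1$,
$$
-\log|\tau(u)|=(A_1e^{-vy}+A_2e^{vy})\sin vx+O(N^{-2}e^{2v|y|}),
$$
with real $A_1,A_2=O(1/N)$. By~\eqref{inv}, this extends to a fixed disk about $0$. Passing to conjugate harmonic functions, we obtain, in $\Sigma'$ and near $0$,
$$
\log\tau(u)=i\phi+i(A_1e^{ivu}-A_2e^{-ivu})+O(N^{-2}e^{2v|y|}),\qquad\phi\in\mathbb R.
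$$
By~\eqref{taylor}, the coefficients of $u$ and $u^2$ in $\log\tau$ are $-\theta vH_0$ and $-\frac i2\theta v^2P_0$. Therefore $A_1=\theta h+O(N^{-2})$ and $A_2=\theta\bar h+O(N^{-2})$.

For $a\le\lceil n/2\rceil$, iterating~\eqref{approx} gives $\tau_a(\frac n4)=\prod_{j=1}^a\tau(\frac n4+\frac{a+1}2-j)$ up to an exponentially small error. The argument of this product is $a\phi+O(N^{-2})$, because $\cos vx$ is odd about $n/4$. Now~\eqref{adj} with $a=\lfloor n/2\rfloor$ shows that $n\phi\in\pi\Z+O(N^{-2})$.
\end{proof}

\begin{lemma}\label{l:low}
For every $E$ there is $r$ such that, for large $N$, all eigenvectors of energy $\le E$ are $r$-regular, even with $\frac34$ in place of $\frac12$.
\end{lemma}

\begin{proof}
It suffices to consider an arbitrary sequence of such eigenvectors with $N\to\infty$. Differentiate~\eqref{PJ} in $x$ at $u=0$, which is legitimate by~\eqref{inv}:
$$
\theta vH_0=q_+-q_-,\qquad q_\pm=\int\frac{v\,d\mu_\pm(u')}{\cosh vy'-\cos vx'}.
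$$
By~\eqref{inv}, a small fixed neighborhood of $0$ contributes an exponentially small amount to $q_-$. Thus $q_-\le C$ and $q_+\le q_-+C/N$. Put $q=q_++q_-+1/N$ and $\ell=-v^{-1}\log q$. Then $-C\le\ell\le y_N$.

By~\eqref{PJ}, the integral of $\bigl|\log|\tau|\bigr|$ over the part of $\Sigma$ between the heights $y$ and $y+1$ is at most $Cqe^{v|y|}$. Consider subsequential limits of the bounded functions $\tau_a(\cdot+iy)$, where $y$ depends on $N$. If $\ell-|y|\to\infty$, the limit of $\tau_1$ is a constant of modulus $1$. The error in~\eqref{approx} disappears in the limit, so the same holds for all $\tau_a$. Hence there is $r_1$ such that, for large $N$,
\beq\label{34}
|\tau_a(u)|\ge\tfrac34\qquad\text{for }u\in\Sigma',\ |y|\le\ell-r_1.
\eeq

It remains to show that $Nq$ is bounded. Suppose that $Nq\to\infty$ along a subsequence. Then~\eqref{approx} also becomes exact in the limits taken at the heights $\pm\ell$. There the limit of $\tau_1$ is not identically zero, and by induction neither is the limit of any $\tau_a$. By~\eqref{bd}, the density of $\mu_-$ tends to $0$ in measure on $\ell-r_1\le|y|\le\ell+r_2$, for every $r_2$. This range therefore contributes $o(q)$ to $q_-$. Smaller heights contribute $O(1/N)$, by~\eqref{bd} and~\eqref{34}. Larger heights contribute at most $Ce^{-vr_2}q$. So $q_-=o(q)$, whence $q=o(q)$, a contradiction.
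\end{proof}

In particular, $H_0\ge-C$.

\section{The ground state energy}\label{sec:gs}

The following formula was derived heuristically by de Vega \cite{dV}.

\begin{theorem}\label{th:gs}
The smallest eigenvalue of $H_0$ tends to $-\frac{n-1}{12}$. Equivalently, that of $H$ is $Ne-\frac{\pi v(n-1)}{6N}+o(1/N)$.
\end{theorem}

\subsection{The upper bound}

We construct real Bethe roots by minimizing a form of the Yang--Yang action. For $0<j<n$ take $N_j=N(n-j)/n$ real points, the roots of level $j$. Let $\nu_j(x)$ be the number of them to the left of $x$, minus $N_j/2$. Put $\nu_0=\frac N2\operatorname{sgn}$ and $\nu_n=0$. Let $p_s(x)=\frac s{2\pi}(x^2+s^2/4)^{-1}$, whose Fourier transform is $e^{-s|k|/2}$, and
$$
Z_j=p_1*(\nu_{j-1}+\nu_{j+1})-p_2*\nu_j,\qquad \phi_j=\nu_j-Z_j.
$$
Let $I$ be the adjacency matrix of the path $1,\ldots,n-1$. Let $\A=1+\B$ be the convolution operator with symbol $e^{-|k|/2}(2\cosh\frac k2-I)$; it satisfies $C^{-1}\le\A\le C$. Let $\rho_j$ be the odd function with
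\beq\label{rho}
\rho_j'(x)=\frac1n\,\frac{\sin(\pi j/n)}{\cosh vx-\cos(\pi j/n)},\qquad
\widehat{\rho_j'}(k)=\frac{\sinh((n-j)k/2)}{\sinh(nk/2)}.
\eeq
Then $\A\rho'=(p_1,0,\ldots,0)$, so $\phi=\A f$ with $f=\nu-N\rho$.

The function $\langle f,\A f\rangle$ of the roots tends to infinity when a root does. Choose a minimizer. Moving one root from a point $\la$ to the right or to the left gives $\phi_j(\la+0)\le\frac12$ and $\phi_j(\la-0)\ge-\frac12$. So the roots of each level are distinct, and $\phi_j(\la\pm0)=\pm\frac12$. Exponentiating, we obtain the Bethe equations
$$
\prod_{\la'\text{ of level }j}\frac{\la-\la'+i}{\la-\la'-i}=-\prod_{\la'\text{ of level }j\pm1}\frac{\la-\la'+i/2}{\la-\la'-i/2},
$$
where level $0$ consists of $N$ zeros. A real solution with distinct roots in each level defines a space of polynomials with discrete Wronskian $u^N$ \cite{MV}, and every such space corresponds to a joint eigenvector in $\X_N$ \cite{MTV}. Its $H$-eigenvalue is $N-2\pi\int p_1\,d\nu_1$. Since $e=1-2\pi\int p_1\rho_1'$, its energy is
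\beq\label{en}
\frac Nv\sum_j\int\rho_j''\phi_j=-\sum_j\int\chi_j\phi_j\bigl(Z_j'+(\B f)_j'\bigr),\qquad\chi_j=-\frac{\rho_j''}{v\rho_j'}.
\eeq
The functions $\chi_j$ tend to $\pm1$ exponentially fast at $\pm\infty$.

{\it We claim that the $L^2$-norms of $f$ on unit intervals are uniformly bounded.} For each $j$, cut the interval where $N\rho_j'\ge C_0$, with $C_0$ large, into cells on which $N\rho_j$ grows by $1$, discarding an incomplete cell. Their lengths $\delta$ satisfy $\sum\delta^2\le C$, and $\rho_j'$ varies on a cell by a factor $1+O(\delta)$. Let $f^0$ be obtained from $f$ by averaging on each cell, and let $f^1=f-f^0$. The kernel of $\B$ and its derivatives are $O((1+x^2)^{-1})$. Hence $\|\B f^1\|\le C\|\delta f^1\|$ and $|\langle f^1,\B f^1\rangle|\le C\|\delta f^1\|^2$, so that
$$
\langle f,\A f\rangle\ge C^{-1}\|f^0\|^2+\sum_{\rm cells}(1-C\delta^2)\int|f^1|^2.
$$
The values of $\nu_j$ differ by integers, so each summand is at least $\delta(1-C\delta)/12$. On the other hand, take as a competitor the function $N\rho_j$ rounded to $\Z+N_j/2$. It has $f^0=O(\delta)$ on cells and gives a value at most $\sum\delta/12+C$. Thus both $\|f^0\|$ and the total excess of the summands over their lower bounds are $O(1)$. The claim follows.

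Consequently, $\phi$ has bounded $L^2$-norms on unit intervals, and $Z'=N\rho'+O(1)$. On a fixed interval, $Z_j$ is increasing, $\phi_j$ falls from $\frac12$ to $-\frac12$ between consecutive roots, and the roots become dense. So $\phi_j\to0$ and $\phi_j^2\to\frac1{12}$ weakly on compact sets.

The function $\phi_j^2$ is continuous, vanishes at infinity, and has derivative $-2\phi_jZ_j'$. Hence the terms with $Z_j'$ in~\eqref{en} give $-\frac12\sum_j\int\chi_j'\phi_j^2\to-\frac{n-1}{12}$. Further, $(\B f)'=\kappa*\phi$, where $\kappa$ is the derivative of the kernel of $1-\A^{-1}$. It is an odd function with values in symmetric matrices. It is $O((1+|x|)^{-3})$, since the symbol is a smooth rapidly decaying function of $|k|$. The remaining terms of~\eqref{en} are thus
$$
-\frac12\sum_{j,l}\iint(\chi_j(x)-\chi_l(x'))\,\kappa_{jl}(x-x')\,\phi_j(x)\phi_l(x')\,dx\,dx'.
$$
The suprema of this kernel over unit squares are summable, so the integral tends to $0$. This proves the upper bound.

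\subsection{The lower bound}

We show that $\liminf\bar h\ge-\frac{n-1}{24}$ for every sequence of eigenvectors of bounded energy; the case of $h$ is symmetric. We compare the eigenvalues with a positive solution of the $T$-system, and apply to that solution the dilogarithm computation of Kl\"umper and Pearce \cite{KP}.

Pass to a subsequence along which $\bar h$ and the functions $\log|\tau_{a,s}(\frac n4+i(y_N+y))|$ converge. Denote the limits of the latter by $\zeta_{a,s}(y)$. Then $\zeta_{0,s}=\zeta_{n,s}=0$, $\zeta_{a,0}=-2e^{-vy}\sin\frac{\pi a}n$, and $\zeta_{a,s}\le\log d_{a,s}$. By subharmonicity in a strip of width $1$ and~\eqref{Tsys},
\beq\label{sub}
\zeta_{a,s}\le\frac1{2\cosh\pi y}*\log\bigl(e^{\zeta_{a+1,s}+\zeta_{a-1,s}}+e^{\zeta_{a,s+1}+\zeta_{a,s-1}}\bigr).
\eeq
The right-hand side is monotone in $\zeta$, and its kernel has mass $\frac12$. Also, $d_{a,s}^2=d_{a+1,s}d_{a-1,s}+d_{a,s+1}d_{a,s-1}$. Iterate the right-hand side starting from $\log d_{a,s}$, keeping the boundary values. The iterates decrease to a solution $\xi\ge\zeta$ of~\eqref{sub} with equality. It is nondecreasing in $y$, and $\log d_{a,s-1}\le\xi_{a,s}\le\log d_{a,s}$ for $s\ge1$.

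These two bounds are the limits of $\xi_{a,s}$ at $-\infty$ and $+\infty$. Indeed, at $-\infty$ the equation for $s=1$ is linear and gives $\xi_{a,1}=0$. At either end, the distance between the limit and the bound tends to $0$ as $s\to\infty$. A positive maximum of it would propagate to all four neighbors, and hence to $a=0$.

Put $\log Y_{a,s}=\xi_{a,s+1}+\xi_{a,s-1}-\xi_{a+1,s}-\xi_{a-1,s}$ and $F_{a,s}=\log(1+Y_{a,s})$. As vectors indexed by $a$, we have $\xi_s={\cal G}*F_s$, where $\cal G$ has symbol $(2\cosh\frac k2-I)^{-1}$. Thus ${\cal G}_{1a}=\rho_a'$. By~\eqref{exp}, $\zeta_{1,1}=-2\pi e^{vy}\lim\bar h+O(e^{2vy})$. Letting $y\to-\infty$ in $\zeta_{1,1}\le\xi_{1,1}$ and using~\eqref{rho}, we get
$$
-2\pi\lim\bar h\le\frac2n\,\gamma,\qquad \gamma=\sum_a\sin\frac{\pi a}n\int e^{-vy}F_{a,1}\,dy.
$$

The operators ${\cal G}*$ and $I{\cal G}*$ are symmetric with respect to the skew form $(f,g)=\sum_a\int(f_a\,dg_a-g_a\,df_a)$. Hence the following sum telescopes:
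$$
\sum_{s=1}^S(F_s,\log Y_s)=(F_1,\xi_0)+(F_S,\xi_{S+1}).
$$
The first term on the right is $4v\gamma$. The second tends to $0$ as $S\to\infty$, since both functions are $O(\log S)$ and have variation $O(1/S)$. We have $Y_{a,s}(-\infty)=Y_{a,s-1}(+\infty)$, $Y_{a,1}(-\infty)=0$, and $Y_{a,s}(+\infty)=\frac{s(s+n)}{a(n-a)}$. So the left-hand side tends to
$$
(n-1)\int_0^\infty\Bigl(\frac{\log(1+Y)}Y-\frac{\log Y}{1+Y}\Bigr)dY=\frac{(n-1)\pi^2}3.
$$
Thus $\gamma=\pi n(n-1)/24$ and $\lim\bar h\ge-\frac{n-1}{24}$. Theorem~\ref{th:gs} is proved.

\section{Estimates for the modes}\label{sec:est}

Fix $E$ and write $\Pi=\Pi_E$. Constants may now depend on $E$.

\begin{lemma}\label{l:wave}
Let $A$ be $\Pi S_m(X)\Pi$ or $\Pi H_m\Pi$, where $0<|m|\le\sqrt N$. Then $\|A\|\le C$. For fixed $m$, both $[P_0,A]+mA$ and $[[A,h],\bar h]$ tend to $0$ in norm.
\end{lemma}

\begin{proof}
By Lemmas~\ref{l:reg} and~\ref{l:low}, on the range of $\Pi$ we have $(-1)^NU=\om e^{i\theta P}$, where $\om$ is now an operator and $P=P_0+O(1/N)$. Since $UAU^{-1}=e^{-im\theta}A$, for large $N$ we get $[\om,A]=0$ and $[P,A]=-mA$. In particular, $A=0$ unless $|m|\le C$.

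Take $u_\pm=\frac n4\pm i(y_N-r)$ and $\la=2\pi e^{-vr}$, with $r$ large. By~\eqref{exp}, for large $N$,
$$
\tau(u_-)=\om(1-\la h+O(\la^2)),\qquad\tau(u_+)=\om(1-\la\bar h+O(\la^2)).
$$
By Lemma~\ref{l:comm}, every double commutator of $A$ with $h$ and $\bar h$ has norm at most $C\la^{-2}+C\la\|A\|$. Since $P_0=h-\bar h$, this gives $\|A\|\le C\la^{-2}+(C\la+o(1))\|A\|$. Choosing $\la$ small, we see that $A$ is bounded. Since $|u_+-u_-|\to\infty$, the same lemma gives $\limsup\|[[A,h],\bar h]\|\le C\la$ for all small $\la$.
\end{proof}

Next we show that the modes do not send vectors of bounded energy to high energies. Let $K=H_0+C\ge1$. We use the sum rule
\beq\label{sum}
D(A):=[A^*,[K,A]]+[A,[K,A^*]]=2A^*KA+2AKA^*-KQ-QK,
\eeq
where $Q=A^*A+AA^*$. Expanding the commutators, we find
\beq\label{ab}
[H_{-m},[H_0,H_m]]=\alpha\{m\}^2+\beta\{m\}^4,\qquad
\alpha=-\frac{D_1+3D_2}{\theta v^3},\quad\beta=\frac{\theta D_2}{v^3},
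\eeq
where $D_1=\sum_x[\si_x,[\si_x,\si_{x+1}]]$ and $D_2=\sum_x[\si_x,[\si_{x+1},\si_{x+2}]]$.

\begin{lemma}\label{l:leak}
We have $\|\Pi\alpha\Pi\|\le C$. For fixed $m\ne0$, the operators $K^{1/2}S_m(X)\Pi$ and $K^{1/2}H_m\Pi$ are uniformly bounded.
\end{lemma}

\begin{proof}
Let $A$ be $S_m(X)$ or $H_m$, with $0<|m|\le\sqrt N$. Let $\la(A)$ be the larger of $\|K^{1/2}A\Pi\|$ and $\|K^{1/2}A^*\Pi\|$. For large $E'$, Lemma~\ref{l:wave} applied to $\Pi_{E'}$ gives $\|A\Pi\|^2\le C_{E'}+\la(A)^2/E'$, and likewise for $A^*$. Then~\eqref{sum} yields
$$
\la(A)^2\le C(1+\|\Pi D(A)\Pi\|).
$$
Since $\|D(S_m(X))\|\le Cm^2$, this settles the case of $S_m(X)$. Put $a=\|\Pi\alpha\Pi\|$ and $\la_m=\la(H_m)$. As $\beta$ is bounded, $\la_m^2\le Cm^4(1+a)$. It remains to bound $a$. We do so using the conservation of $P_0$ and the finite speed of propagation.

Write $A(t)=e^{itH_0}Ae^{-itH_0}$ and $A^\chi=\int\chi(t)A(t)\,dt$. Let $\chi$ be a probability density supported in $[-t_0,t_0]$. Then $A-A^\chi=\int\psi(t)[H_0,A](t)\,dt$ for a bounded function $\psi$ with support in the same interval. Set
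$$
\Phi(m)=\int\psi(t)[P_m(t),P_{-m}]\,dt,\qquad-N/2<m\le N/2.
$$
Then $\Phi(0)=0$. For $m\ne0$, by~\eqref{comm} and~\eqref{ab},
$$
\Phi(m)=-\alpha-\beta\{m\}^2+\{m\}^{-2}[H_m^\chi,[H_0,H_{-m}]].
$$
We can also write $\Phi(m)=\sum_xe^{im\theta x}\Phi_x$, where $\Phi_x$ collects the commutators of local terms shifted by $x$. The Lieb--Robinson bound \cite{LR} says that such a commutator is at most $Ce^{CN|t|-|x|}$ for $|x|\le N/2$. If $t_0$ is small, $\Phi_x$ is therefore exponentially small for $|x|\ge N/4$.

Take a smooth $2\pi$-periodic function $g$ with mean $1$ that vanishes on $[-\frac\pi2,\frac\pi2]$. Write $g(\theta x)=\sum_mg_me^{im\theta x}$. Then $g_0\to1$, and $g_m$ decays faster than any power of $m$, uniformly in $N$. We have $\sum g_m\Phi(m)\to0$. Also $\sum g_m=\sum g_m\{m\}^2=0$, because $g$ vanishes near $0$. Hence
\beq\label{al}
g_0\alpha=-\sum_{0<|m|\le\sqrt N}g_m\{m\}^{-2}[H_m^\chi,[H_0,H_{-m}]]+o(1).
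\eeq

Given $\eps>0$, write $\chi$ as a function of $L^1$-norm at most $\eps$ plus a function whose Fourier transform has compact support. Averaging with the second function changes energies by a bounded amount. So Lemma~\ref{l:wave} gives $\|K^{1/2}H_{\pm m}^\chi\Pi\|\le\eps\la_m+C_\eps$. Moreover, $\|K^{-1/2}[H_0,H_{\pm m}]\Pi\|\le C\la_m$. Now~\eqref{al} implies $a\le C\eps(1+a)+C_\eps\sqrt{1+a}$, so $a$ is bounded.
\end{proof}

\section{The limit}\label{sec:lim}

Fix a nonprincipal ultrafilter on the set of $N$, and take all limits along it. In the ultraproduct of the Hilbert spaces $\X_N$, let $\D$ be the subspace of sequences $(\xi_N)$ with $\xi_N=\Pi_E\xi_N$ for some $E$. Let $\K$ be its closure.

The operators $h$ and $\bar h$ act on $\D$. By Lemma~\ref{l:leak}, for $m\ne0$ the modes $A=S_m(X),H_m$ map $\D$ into $\K$. By Lemma~\ref{l:wave},
$$
[h-\bar h,A]=-mA,\qquad[h,[h,A]]+m[h,A]=0.
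$$
So $A$ is the sum of two operators, which shift $(h,\bar h)$ by $(-m,0)$ and by $(0,m)$. In particular, $A$ preserves $\D$. Write these decompositions as
$$
S_m(X)=J_m(X)+\bar J_{-m}(X),\qquad H_m=\La_m+\bar\La_{-m}.
$$
The relations~\eqref{comm} pass to the limit. Here $P_m$ and $I_m$ are defined by their matrix elements. The operators $S_0(X)$ commute with $\Pi_E$ and, being sums of commutators of modes, are bounded on its range.

\begin{theorem}\label{th:lim}
The operators $J_m$ and $\bar J_m$ generate two commuting unitary representations of $\widehat\sln$ of level~$1$ on $\D$, with $S_0=J_0+\bar J_0$. Their Sugawara operators satisfy
$$
H_m=L_m+\bar L_{-m}\quad(m\ne0),\qquad P_m=L_m-\bar L_{-m}\quad(m\in\Z).
$$
The operator $H_0-L_0-\bar L_0$ commutes with both representations.
\end{theorem}

\begin{proof}
{\it Step 1: commutation relations.} Compare the components of~\eqref{comm} with a given shift of $(h,\bar h)$. This shows that barred operators commute with unbarred ones. (For $[H_m,S_{-m}]=-mI_0$, use also that $I_0$ does not depend on $m$.) For $m,l,m+l\ne0$ it gives
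\begin{gather*}
[J_m(X),J_l(X')]=J_{m+l}([X,X']),\\
[\La_m,J_l(X)]=-lJ_{m+l}(X),\qquad[\La_m,\La_l]=(m-l)\La_{m+l}.
\end{gather*}
Consider the Lie algebra defined by these relations. It maps onto the semidirect product of the Witt algebra and the loop algebra of $\sln$. The kernel consists of combinations of commutators of opposite modes. By the Jacobi identity, such an element commutes with all modes of large index, and these generate the algebra. So we have a perfect central extension, that is, a quotient of $\Vir\ltimes\widehat\sln$.

This defines $J_0$, $\La_0$, a level $k$, and a central charge $c$, as well as their barred versions. The operators $k$ and $c$ are symmetric, central, and bounded on each subspace of bounded energy. The relations~\eqref{comm} with $l=-m$ give
$$
k=\bar k,\quad c=\bar c,\quad S_0=J_0+\bar J_0,\quad P_0=\La_0-\bar\La_0,\quad I_0=\bar J_0-J_0.
$$

Since the energy is bounded below, $\D$ is generated by vectors killed by all positive modes. The Gram matrices of their descendants are polynomials in commuting self-adjoint operators. Hence the usual unitarity restrictions hold at every point of the joint spectrum. In particular, the spectrum of $k$ lies in $\Z_{\ge0}$, and $J=\bar J=0$ on $\ker k$.

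{\it Step 2: $k\le1$.} In~\eqref{sum}, the expectation of $KQ+QK$ in a vector of $\D$ passes to the limit. The other two terms can only decrease. So $D(A)$ computed in $\D$ is at most the limit of $D(A)$ computed in $\X_N$.

Let $X$ range over a basis of traceless Hermitian matrices, orthonormal for the trace form. In $\X_N$,
$$
\sum_X[S_{-m}(X),[H_0,S_m(X)]]=\frac{2\theta\{m\}^2}v(N-nH),
$$
which tends to $2nm^2(1-ne)$ on vectors of bounded energy. In $\D$ the same expression equals $2m^2(n^2-1)k$. Since $e>-1$, we get $k<\frac n{n-1}\le2$.

{\it Step 3: $k=1$.} Suppose that $\xi\in\D$ is a unit vector with $k\xi=0$. Then $S_m(X)\xi=0$ for all $m$ and $X$. Take $u=i(y_N-r_0)$, with $r_0$ so large that $\|\tau(u)\xi\|^2\le2$; this is possible by~\eqref{bd} and Lemma~\ref{l:low}. Put $M^X=\tr(XM(u))/B(u)^N$. The matrix $M(u)/B(u)^N$ is unitary, so
$$
\sum_X\|M^X\xi\|^2=n-\frac1n\|\tau(u)\xi\|^2\ge1.
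$$
We get a contradiction by showing that every $\eta=M^X\xi$ is zero.

First, $\eta\in\K$. Let $w$ range over a fixed fine grid in $\Sigma'$ with $|\Im w|\le y_N-r$, where $r$ is much larger than $r_0$. On the eigenvectors occurring in $\xi$ we have $|\tau_a(w)|\ge\frac34$. So by Lemma~\ref{l:comm}, the projection of $\eta$ onto the eigenvectors with $|\tau_a(w)|\le\frac35$ has norm at most $C/|u-w|$. The squares of these bounds sum to at most $C/(r-r_0)$. The $\tau_a$ are uniformly Lipschitz on $\Sigma'$, so all the remaining eigenvectors are $(r+1)$-regular. By Lemma~\ref{l:reg} they have bounded energy. Letting $r\to\infty$ proves the claim.

Second, $\eta\perp\ker k$. Indeed, $\sln$ acts trivially on $\ker k$, whereas $\eta$ transforms in the adjoint representation.

Finally, let $X'$ be Hermitian with $\tr X'^2=1$. As in Lemma~\ref{l:comm},
$$
[S_m(X'),M^X]=(e^{im\theta}-1)\sum_xe^{im\theta x}W_x+O(1).
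$$
Here $W_x$ is obtained from $M^X$ by inserting $X'$ between the factors $x$ and $x+1$, and $\|W_x\|\le C$ by unitarity. By Parseval's identity, $\lim\|S_m(X')M^X\xi_N\|\le ma_m$ for $m>0$, where $\sum a_m^2<\infty$. Take $\zeta\in\D$. For large $m$, the vector $S_m(X')\zeta=\bar J_{-m}(X')\zeta$ has norm at most $\sqrt m\|\zeta\|$, and
$$
S_{-m}(X')S_m(X')\zeta=mk\zeta+J_{-m}(X')\bar J_{-m}(X')\zeta.
$$
The last vector has norm $O(m)$ and energy at least $2m-C$. Its inner product with $\eta\in\K$ is therefore $o(m)$. Hence $|\langle k\zeta,\eta\rangle|\le C\sqrt m\,a_m+o(1)$. Since $\liminf\sqrt m\,a_m=0$, the vector $\eta$ is also orthogonal to the range of $k$. Thus $\eta=0$.

{\it Step 4: $c<n-\frac12$.} In $\D$,
$$
[H_{-m},[H_0,H_m]]=2m^2(\La_0+\bar\La_0)+\frac c6(m^4-m^2).
$$
Compare this with~\eqref{ab} as in Step~2. By Lemma~\ref{l:leak}, $\alpha$ is bounded on vectors of bounded energy. Letting $m\to\infty$, we get $c\le6\lim\beta$ as quadratic forms. The same bound shows that on such vectors, up to $O(1/N)$,
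$$
3D_2=-D_1=2\sum_x(\si_x\si_{x+1}\si_x-\si_x).
$$
In each of the three irreducible representations of ${\mathfrak S}_3$ one checks that $\si_1\si_2\si_1\le3+2\si_1+2\si_2$. Therefore $\lim D_2/N\le2(1+e)$, and
$$
c\le\frac{3n^3(1+e)}{\pi^2}=n-\frac6{\pi^2}\sum_{j\ge1}\frac n{j^2(nj+1)}.
$$
For $n=2$ this equals $48(1-\log2)/\pi^2=1.492\ldots<\frac32$. The sum increases with $n$, so $c<n-\frac12$ for all $n$.

{\it Step 5: the Sugawara formula.} Since $k=1$, the operators $\La_m-L_m$ commute with the currents. They form a unitary representation of $\Vir$ with central charge $c-(n-1)<\frac12$, in which every vector is killed by all sufficiently long products of positive modes. By the theorem of Friedan, Qiu, and Shenker \cite{FQS}, the only unitary highest weight module with central charge less than $\frac12$ is the trivial one. Hence $\La_m=L_m$, and likewise $\bar\La_m=\bar L_m$. The last assertion holds because $H_0$ and $L_0+\bar L_0$ have the same commutators with the currents.
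\end{proof}

\begin{proof}[Proof of Theorem~{\rm\ref{main}}]
By Theorem~\ref{th:gs}, the sequence $(\Om_N)$ defines a vector $\Om_\infty\in\D$ of energy $-\frac{n-1}{12}$, the smallest possible. It is therefore killed by all positive modes.

Let $X\in\sln$ be real and diagonal, and let $t$ be real. Replacing each $\si_x$ by $e^{it\theta X_x}\si_xe^{-it\theta X_x}$ turns $H_0$ into $H_0+tI_0(X)+O(t^2)$, uniformly in $N$. In the basis of Sec.~\ref{sec:main} this changes only the phases of the off-diagonal entries. So it cannot lower the minimum on the zero weight space. Letting $t\to\pm0$, we see that the form $I_0(X)$ vanishes on the zero weight vectors of minimal energy in $\D$. This subspace is invariant under $I_0(X)=\bar J_0(X)-J_0(X)$. Hence $J_0(X)\Om_\infty=\bar J_0(X)\Om_\infty=0$.

The top components of the level~$1$ modules are the exterior powers of $\C^n$, and only the trivial one has a zero weight. So $\Om_\infty$ generates a copy of $\W$ in $\D$. On this copy $H_0=L_0+\bar L_0-\frac{n-1}{12}$.

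Choose a basis of $\W$ consisting of monomials in the $J_{-m}(X)$ and $\bar J_{-m}(X)$, $m>0$, applied to $\Om$. For a monomial of degree $d$, define its image under $i_N$ by replacing $\Om$ with $\Om_N$, and $J_{-m}$ and $\bar J_{-m}$ with
$$
\tfrac12\Pi_d\bigl(S_{-m}+\tfrac1m[H_0,S_{-m}]\bigr)\quad\text{and}\quad\tfrac12\Pi_d\bigl(S_m+\tfrac1m[H_0,S_m]\bigr),
$$
respectively. This definition does not involve the ultrafilter. For every ultrafilter, the sequence $(i_Nw)$ represents the image of $w$ in $\D$. So, by Theorem~\ref{th:lim}, assertions 1)--4) hold along every ultrafilter, and hence as ordinary limits.
\end{proof}

\begin{corollary}
Let $A_N^1,\ldots,A_N^r$ be self-adjoint linear combinations of finitely many $H_m$ and $S_m(X)$, with coefficients independent of $N$. Let $A^1,\ldots,A^r$ be their limits from Theorem~{\rm\ref{main}}. Then, for $w,w'\in\W$,
$$
\langle e^{iA_N^1}\cdots e^{iA_N^r}i_Nw,i_Nw'\rangle\to\langle e^{iA^1}\cdots e^{iA^r}w,w'\rangle.
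$$
\end{corollary}

\begin{proof}
The $A^j$ satisfy linear energy bounds \cite{GW}, so they are essentially self-adjoint on $\W$. They are approximated strongly on this core, and the Trotter--Kato theorem applies.
\end{proof}

In particular, the projective action of the diffeomorphisms of the circle generated by the $L_m+\bar L_{-m}$, flow by flow, is a limit of unitary elements of $\C[\sN]$.

\medskip\noindent{\bf Remark.}
For $n=2$, the eigenvalues of $L_0$ are the stable major indices $r(t)$ of infinite two-row tableaux $t$ \cite{TV}. Theorem~\ref{main} thus shows that all the numbers $r(t)+r(t')-\frac1{12}$ are limits of eigenvalues of $H_0$. For any $n$, Theorem~\ref{th:lim} shows that every vector of bounded energy lies in a sum of tensor products of level~$1$ modules, on which the modes with $m\ne0$ obey the Koo--Saleur formula. One expects that there are exactly $n$ summands, one for each fundamental weight of $\widehat\sln$, and that $H_0-L_0-\bar L_0=-\frac{n-1}{12}$ on all of them. We have identified only the summand generated by the ground state.

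\end{document}
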